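\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\abs}{\mathrm{abs}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

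\title[Generic smoothness in relative dimension three]{Generic smoothness of Fano fibrations\\ of relative dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a regular and geometrically normal Fano threefold over a field of characteristic $p$. We prove that $X$ is smooth if $p>103$, and that $p>61$ suffices unless $X$ is a sextic double solid without global vector fields. The number $61$ is optimal.

To this end, we show that for $p\geq 23$ every non-smooth $X$ is, over the separable closure, the reduction of a smooth Fano threefold in characteristic $0$, and that each singular point accounts for at least $p-1$ of its third Betti number. As an application, $61$ is the largest characteristic in which a singular normal Fano threefold has a regular twisted form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $k$ is a possibly imperfect field of characteristic $p>0$, and a bar denotes base change to an algebraic closure. A \emph{regular Fano variety} is a regular projective variety $X$ over $k$ with $H^0(X,\OO_X)=k$ and $-K_X$ ample. Such varieties arise as generic fibers of Fano fibrations with smooth total space, and the fibration is generically smooth precisely if $X$ is smooth over $k$. This can fail, and it is a basic problem of birational geometry in positive characteristic to find the primes for which it does.

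For curves, the only such prime is $2$. For surfaces, Patakfalvi and Waldron \cite{PW} proved geometric normality for $p\geq 5$, and Bernasconi and Tanaka \cite[Proposition 5.2]{BT} proved smoothness for $p>7$. Martin and Stadlmayr \cite{MS} classified the RDP del Pezzo surfaces with global vector fields in odd characteristic, and showed that $7$ is optimal by twisting the double plane branched over the Klein quartic curve.

In dimension three, much is known about \emph{smooth} Fano varieties \cite{SB,Tan23,KT}, and Jiang \cite{Jia} has obtained boundedness results for singular ones in large characteristic. To our knowledge, no explicit bound for generic smoothness was known. Our main result gives one, with no restriction on the Picard rank or on the ground field.

\begin{Theorem}[= Theorem \ref{thm: smooth}]\label{thm: intro1}
Let $X$ be a regular and geometrically normal Fano threefold over $k$. Then $X$ is smooth in each of the following cases:
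\begin{enumerate}
\item $p>103$.
\item $p>61$ and $(-K_X)^3\neq 2$.
\item $p>61$ and $H^0(X,T_{X/k})\neq 0$.
\end{enumerate}
The bound $61$ in {\rm (2)} and {\rm (3)} is optimal.
\end{Theorem}

Applied to a generic fiber, this gives the following.

\begin{Corollary}
Let $f:\cX\to T$ be a projective morphism of varieties over an algebraically closed field of characteristic $p>103$, with $\cX$ smooth, $f_*\OO_\cX=\OO_T$, $-K_\cX$ relatively ample, and $\dim\cX-\dim T=3$. If the general fiber of $f$ is normal, then it is smooth.
\end{Corollary}

The two bounds come from the topology of complex Fano threefolds: the sextic double solid has $b_3=104$ and the quartic has $b_3=60$. The next theorem provides the link.

\begin{Theorem}[= Theorem \ref{thm: structure}]\label{thm: intro2}
Let $k$ be separably closed with $p\geq 23$, and let $X$ be a regular and geometrically normal Fano threefold over $k$ which is not smooth. Then:
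\begin{enumerate}
\item A general member of $|-K_X|$ is a smooth K3 surface, and the set $\Sigma$ of non-smooth points of $X$ is finite.
\item $X$ lifts to a Cohen ring of $k$, and the geometric generic fiber $Y$ of the lift is a smooth Fano threefold.
\item $(p-1)\cdot|\Sigma|\leq b_3(Y)$.
\end{enumerate}
\end{Theorem}

In Section \ref{sec: milnor}, we show that the vanishing cycles at an isolated non-smooth point of a regular variety have dimension a positive multiple of $p-1$. This is an analogue of Tate's genus change theorem \cite{Tat}; compare Schr\"oer's divisibility of Tjurina numbers by $p$ \cite{Sch}. In Section \ref{sec: K3}, we find the K3 surfaces by adapting arguments of Shokurov \cite{Sho} and Iskovskikh (see \cite{IP}), whose counterparts for smooth threefolds in characteristic $p$ are in \cite{SB,Tan23}.

The lift is constructed in Section \ref{sec: lift}. Smooth Fano threefolds lift by a theorem of Kawakami and Tanaka \cite{KT}. Our argument needs a non-smooth point. It attaches to the obstruction space certain quadratic forms on $H^0(X,-K_X)$, and these vanish because that point is not rational.

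\begin{Remark}
Two questions are not settled here. First, we assume geometric normality rather than prove it. Second, we do not decide whether non-smooth regular sextic double solids exist for the nine primes from $67$ to $103$. Thus, we do not claim that Theorem \ref{thm: intro1}(1) is optimal.
\end{Remark}

\section{An application: Regular twists of Fano threefolds}

Let $Z$ be a projective variety over an algebraically closed field $k_0$. A \emph{twisted form} of $Z$ is a variety $X$ over an extension $k\supseteq k_0$ with $\overline X\cong Z_{\bar k}$. If $Z$ is singular and $X$ is regular, then $\Aut_Z$ is not smooth by \cite[Proposition 2.1]{MS}. In particular, $Z$ and $X$ have non-zero global vector fields. The following example is modeled on \cite[Example 2.3]{MS}.

\begin{Example}\label{ex: Klein}
Let $p=61$ and $k=k_0(t)$, and consider
$$
X=\{tx_0^3x_1+x_1^3x_2+x_2^3x_3+x_3^3x_4+x_4^3x_0=0\}\subseteq\PP^4_k.
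$$
Denote the five summands by $m_i$ with $i\in\mathbb Z/5$. The matrix of exponents has determinant $3^5+1=4\cdot 61$. Hence, as $(x_i)$ runs through $(\bar k^\times)^5$, the tuple $(m_i)$ takes every value in $(\bar k^\times)^5$, each finitely often. In particular, $X$ is a twisted form of the Klein quartic threefold, which is the member $t=1$.

At a singular point of $\overline X$, we have $m_{i-1}+3m_i=0$ for all $i$. If one $m_i$ vanishes, then all do. In that case $x_i\neq 0$ implies $x_{i+1}=0$, and then the derivative with respect to $x_{i+1}$ does not vanish. So all singular points lie in the torus, and they are the solutions of $m_{i-1}=-3m_i$. Since $(-3)^5=1$ in $k$, these form a finite and non-empty set. Thus, $X$ is geometrically normal and not smooth.

At these points, the derivative $m_0/t$ with respect to $t$ is non-zero. Therefore, the total space over $\operatorname{Spec}k_0[t,t^{-1}]$ is smooth over $k_0$, and its generic fiber $X$ is regular. Note that equality holds in Theorem \ref{thm: intro2}(3).
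\end{Example}

Together with Theorem \ref{thm: intro1}(3), this yields:

\begin{Corollary}
The largest characteristic in which a singular normal Fano threefold over an algebraically closed field has a regular twisted form is $61$.
\end{Corollary}

\section{Preliminaries on regular Fano threefolds}

We begin with a vanishing theorem. The method is due to Ekedahl and Koll\'ar \cite[Section II.6]{Kol}.

\begin{Lemma}\label{lem: vanishing}
Let $p\geq 11$, let $T$ be a regular projective variety over $k$ of dimension $n\in\{2,3\}$, and let $L$ be a nef and big divisor with $K_T\cdot L^{n-1}\leq 0$ and $H^1(T,-mL)=0$ for $m\gg0$. Then $H^1(T,-L)=0$.
\end{Lemma}

\begin{proof}
Otherwise, after replacing $L$ by some $p^eL$, a non-zero class in $H^1(T,-L)$ is killed by Frobenius. By \cite[II.6.1]{Kol}, it defines a purely inseparable cover $Z\to T$ of degree $p$, where $Z$ is integral and Gorenstein and $K_Z$ is the pullback of $K_T-(p-1)L$.

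Let $Z'$ be the normalization of an irreducible component of $\overline Z_{\rm red}$. The pullback of $K_Z$ is linearly equivalent to $K_{Z'}$ plus an effective divisor, by the conductor formula and \cite[Theorem 4.2]{Tan18} (see also \cite[Theorem 1.1]{JW}). Hence,
$$
-K_{Z'}\cdot L^{n-1}\geq(p-1)L^n>2nL^n.
$$
So a general complete intersection curve $C\subseteq Z'$ for an ample class close to $L$ satisfies $-K_{Z'}\cdot C>2n\,L\cdot C$. By bend and break \cite[Theorem II.5.8]{Kol}, a general point of $Z'$ lies on a curve $\Gamma$ with $L\cdot\Gamma\leq 2n(L\cdot C)/(-K_{Z'}\cdot C)<1$. This is impossible, as $L$ is big and Cartier.
\end{proof}

\begin{Notation}\label{not}
For a regular Fano threefold $X$, we write $H=-K_X$ and $H^3=2g-2$.

The \emph{generic member} of a linear system is the member over a separable closure of the function field of its parameter space. On a regular variety, it is regular away from the base locus, because there the universal member is a projective bundle over the variety.
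\end{Notation}

\begin{Lemma}\label{lem: RR}
Let $p\geq 11$ and let $X$ be a regular and geometrically normal Fano threefold. Then:
\begin{enumerate}
\item $H^1(X,-mH)=0$ for $m\geq 1$, and $H^i(X,\OO_X)=0$ for $i\geq1$.
\item $H\cdot D^2$ is even for every divisor $D$, and $h^0(X,H)\geq\chi(X,H)=g+2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first vanishing is Lemma \ref{lem: vanishing}. By Serre duality, $\OO_X$ and $\OO_X(H)$ have no cohomology in degrees $2$ and $3$. So $\Pic^0_X$ is smooth, and it is proper because $\overline X$ is normal. If $H^1(X,\OO_X)\neq 0$, we obtain a non-constant morphism from $\overline X$ to an abelian variety. Let $L$ be the pullback of an ample divisor.

Composing with Frobenius, we find maps $h:B\to\overline X$ from smooth projective curves of a fixed genus $\gamma$ with $\deg h^*L$ arbitrarily large. Since $X$ is regular, it spreads out to a family whose total space is smooth over $\FF_p$. Thus, $\overline X$ is a fiber of a flat projective morphism from a smooth $\bar k$-scheme $\cX$ to a smooth affine one. Deformations of $h$ in $\cX$ that fix a point stay inside $\overline X$, and they form a space of dimension at least $\deg h^*H-\gamma\dim\cX$. By \cite[Section II.5]{Kol}, we can break off rational curves until $\deg h^*H\leq\gamma\dim\cX$. This does not change $\deg h^*L$, which contradicts the ampleness of $mH-L$ for $m\gg 0$. So (1) holds.

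Riemann--Roch gives $\chi(D)+\chi(-D)-2\chi(\OO_X)=\frac12H\cdot D^2$ and $\chi(H)=\frac12H^3+3\chi(\OO_X)$, which proves (2).
\end{proof}

\section{On the Milnor number of a regular point}\label{sec: milnor}

From now on, $k$ is separably closed and $p$ is odd. Let $\Lambda$ be a Cohen ring of $k$, that is, a complete discrete valuation ring with uniformizer $p$ and residue field $k$. We fix a prime $\ell$ which is a primitive root modulo $p$, and we write $e(-)$ for the $\ell$-adic Euler characteristic.

For a flat family of local complete intersections of dimension $n$ over a discrete valuation ring, the complex of vanishing cycles of $\QQ_\ell[n]$ is perverse \cite{Ill}. So, at an isolated non-smooth point $x$ of the special fiber, the vanishing cycles form a single vector space $\Phi_x$ in degree $n$.

\begin{Proposition}\label{prop: milnor}
Let $\cX$ be flat and of finite type over $\Lambda$, with regular special fiber $X$ of dimension $n\geq1$. Let $x$ be an isolated non-smooth point of $X$ and set $\mu_x=\dim\Phi_x$. Then:
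\begin{enumerate}
\item The wild inertia group has no non-zero invariants in $\Phi_x$.
\item There is a complete intersection $V\subseteq\PP^N_k$ with a single non-smooth point, at which it has the same henselization as $X$ at $x$, such that $\mu_x=(-1)^n(e_0-e(\overline V))$. Here, $e_0$ is the Euler characteristic of a smooth complete intersection of the same type.
\item $\mu_x$ is a positive multiple of $p-1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For (1), let $m$ be prime to $p$. The base change of $\cX$ to $\Lambda[p^{1/m}]$ contains the regular scheme $X$ as a Cartier divisor, so it is regular at $x$. By absolute purity \cite{Fuj}, the generic fiber of its henselization at $x$ has cohomology $\mathbb Z/\ell^r$ in degrees $0$ and $1$ and no other, with $H^1$ generated by the Kummer class of $p^{1/m}$. These classes die in the limit over $m$. So the tame vanishing cycles are zero, which is (1).

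For (2), write $\cX$ near $x$ as the zero locus of polynomials $f_1,\ldots,f_c$ on $\mathbb A^N_\Lambda$ with $c=N-n$. Let $R$ be the henselization of $\mathbb A^N_\Lambda$ at $x$, with maximal ideal $\mm$, and let $J$ be the ideal of maximal minors of the Jacobian matrix. The generic fiber of $R/(f)$ is regular of characteristic $0$, hence smooth. So $\mm^j\subseteq(f)+J$ for some $j$.

Choose general forms $g_1,\ldots,g_c$ of large degree subject to $g_i\equiv f_i \bmod\mm^{2j+2}$. They define $\mathcal V\subseteq\PP^N_\Lambda$, whose special fiber $V$ is smooth away from $x$ by Bertini's theorem. In $A=R/(g)$, Nakayama's lemma gives $\mm^jA\subseteq JA$, so $f_i\in J^2\mm^2A$. By Tougeron's implicit function theorem \cite[Lemma 5.11]{Art}, there is a $\Lambda$-homomorphism $R/(f)\to A$ which is the identity modulo $\mm^2$. Both rings are regular and henselian of the same dimension, so it is an isomorphism. Thus, $\mathcal V$ has the same vanishing cycles as $\cX$ at $x$, and (2) follows.

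For (3), note that wild inertia acts on $\Phi_x$ through a finite $p$-group. On each non-trivial irreducible $\QQ_\ell$-representation of a $p$-group, the image of the group has a central element of order $p$, which has no non-zero fixed vectors. By (1), every irreducible summand of $\Phi_x$ is therefore a vector space over $\QQ_\ell(\zeta_p)$. By our choice of $\ell$, this field has degree $p-1$.

It remains to show that $\mu_x>0$. Let $P$ be the singular point of $\overline V$. The $c$-tuples of forms over $\bar k$ which vanish at $P$ and whose Jacobian matrix has rank less than $c$ at $P$ form an irreducible variety. Its general member defines a complete intersection $V_1$ whose only singularity is an ordinary double point, so $(-1)^n(e_0-e(V_1))=1$. Moreover, $(-1)^n(e(V_1)-e(\overline V))$ is the dimension of the vanishing cycles of a degeneration of $V_1$ to $\overline V$, hence non-negative. Adding the two, we get $\mu_x\geq1$.
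\end{proof}

\begin{Corollary}\label{cor: K3}
Let $S$ be a regular projective surface over $k$ with $H^0(S,\OO_S)=k$, $H^1(S,\OO_S)=0$ and $\omega_S\cong\OO_S$. If $S$ has only finitely many non-smooth points and $p\geq23$, then $S$ is smooth.
\end{Corollary}

\begin{proof}
Let $T$ be a normal projective Gorenstein surface over $\bar k$. Noether's formula on a resolution expresses $12\chi(\OO_T)-K_T^2-e(T)$ as a sum of contributions of the singular points, each depending only on the henselization. Near a non-smooth point $x$, the surface $S$ is a complete intersection, so it lifts to $\Lambda$. Taking $T=\overline V$ as in Proposition \ref{prop: milnor}(2), we see that the contribution of $x$ is $\mu_x$. Hence,
$$
24=e(\overline S)+\sum_x\mu_x.
$$
We have $b_1(\overline S)=0$, since $\Pic^0_S$ is trivial. As $S$ is regular, absolute purity shows that its $\ell$-adic cohomology, which is that of $\overline S$, satisfies Poincar\'e duality. So $e(\overline S)=2+b_2(\overline S)\geq3$ and $\sum\mu_x\leq21<p-1$. By Proposition \ref{prop: milnor}(3), the sum is empty.
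\end{proof}

\section{Finding K3 surfaces in the anti-canonical system}\label{sec: K3}

In this section and the next, $p\geq23$ and $X$ is a regular and geometrically normal Fano threefold over the separably closed field $k$. Let $\varphi:X\dashrightarrow W$ be the map given by $|H|$, where $W$ is the closure of its image.

By \cite{CP}, there is a sequence of blow-ups in regular centers $\sigma:\wt X\to X$ such that the moving part $\wt M$ of $|\sigma^*H|$ is base point free. We continue to write $H$ for its pullbacks.

\begin{Proposition}\label{prop: elephant}
Assume that $\dim W\geq2$. Then $|H|$ has no fixed component, and its generic member $S$ is geometrically integral and normal with canonical singularities. Moreover, $H^1(S,\OO_S)=0$, $h^0(S,H)=g+1$ and $h^0(X,H)=g+2$.
\end{Proposition}

\begin{proof}
Write $|H|=|M|+F$ with fixed part $F$. Let $\wt S$ be the generic member of $|\wt M|$ and let $S\in|M|$ be its image.

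The surface $\wt S$ is regular, and it is geometrically irreducible by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}. To see that it is geometrically reduced, fix $D_0\in|H|$. Since $\overline X$ is normal, $f^p\in H^0(\overline X,D_0)$ implies $f\in H^0(\overline X,D_0)$ for every rational function $f$. So this space contains a function with $df\neq0$, and $\wt S$ is generically smooth.

The divisor $K_{\wt X}+H$ is effective, so adjunction and Lemma \ref{lem: RR} give
$$
h^0(\wt S,K_{\wt S}+H)\geq h^0(\wt S,\wt M)\geq h^0(X,H)-1\geq g+1.
$$
On the other hand, the trace map embeds $\sigma_*\omega_{\wt S}$ into $\omega_S=\OO_S(-F)$. Hence, $K_{\wt S}\cdot H\leq0$ and $h^0(\omega_{\wt S})\leq1$.

For $m\gg0$, we have $H^1(\wt S,-mH)=0$ by Serre duality and Serre vanishing, since $R^1\sigma_*\omega_{\wt S}=0$. So Lemma \ref{lem: vanishing} applies, and Riemann--Roch gives
$$
h^0(\wt S,K_{\wt S}+H)=\tfrac12H^2\cdot M+\tfrac12K_{\wt S}\cdot H+\chi(\OO_{\wt S})\leq(g-1)+0+2.
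$$
Thus, equality holds everywhere. It follows that $F=0$, $h^1(\OO_{\wt S})=0$ and $h^0(\omega_{\wt S})=1$. The last equality means that $\sigma_*\omega_{\wt S}=\omega_S\cong\OO_S$, so $S$ is normal with canonical singularities. Finally, $h^0(S,H)=h^0(X,H)-1$ because $H^1(X,\OO_X)=0$.
\end{proof}

\begin{Proposition}\label{prop: free}
Assume that $\dim W=3$. Then:
\begin{enumerate}
\item $|H|$ is base point free, and two general members meet in a smooth curve.
\item If $x$ is a non-smooth closed point of $X$, then $\varphi(x)$ is not $k$-rational.
\end{enumerate}
\end{Proposition}

\begin{proof}
The threefold $W\subseteq\PP^{g+1}$ is non-degenerate, so $\deg W\geq g-1$. Since $\deg\varphi\cdot\deg W=\wt M^3\leq H^3$, we have $\deg\varphi\leq2$. In particular, $\varphi$ is separable.

Let $S'$ be the minimal resolution of the generic member $S$, so that $\omega_{S'}$ is trivial and $H^1(\OO_{S'})=0$. Write a general member of $|H|_{S'}|$ as $B+F'$, where $F'$ is the fixed part. By Bertini's theorem and separability, $B$ is geometrically integral, so $H^1(S',-B)=0$. Thus, $g+1=h^0(S',B)=2+\frac12B^2$, that is, $B^2=H^2$ on $S'$.

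From $H^2=B^2+B\cdot F'+H\cdot F'$, we get $B\cdot F'=H\cdot F'=F'^2=0$. So $F'=0$ by the Hodge index theorem. Now $\OO_B(H)=\omega_B$, and all its sections extend to $X$. By \cite[Theorem 1.6]{Har}, the canonical system of an integral Gorenstein curve of genus $g\geq2$ is base point free, and it is very ample unless the curve is hyperelliptic. So $|H|$ is base point free and $\varphi$ is finite.

\underline{If $\deg\varphi=1$}, then $B$ is not hyperelliptic, so $\varphi|_B$ is a closed immersion. As $B$ is the preimage of a linear subspace, $\varphi$ is unramified along $B$. Also, $B$ avoids the singular locus of $\overline X$, which has dimension at most $1$. So $B$ is smooth by \cite[Th\'eor\`eme 6.3]{Jou}. By Max Noether's theorem, the canonical ring of $B$ is generated in degree $1$. The same then holds for the section rings of $H$ on $S$ and on $X$, so $\varphi$ is a closed immersion.

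\underline{If $\deg\varphi=2$}, then $\overline W$ has minimal degree, hence is normal. In codimension $1$, the map $\overline X\to\overline W$ is a double cover branched over a reduced divisor. A general curve section of $\overline W$ is smooth and transversal to this divisor, so $B$ is smooth.

In both cases, every element of $k(x)$ has degree at most $2$ over $k(\varphi(x))$. This extension is purely inseparable, so it is trivial. Since a regular $k$-rational point is smooth, (2) follows.
\end{proof}

\begin{Proposition}\label{prop: weierstrass}
Assume that $\dim W\leq2$. Then $\dim W=2$, the threefold $X$ has a flat projective lift to $\Lambda$, and the generic member of $|H|$ is regular with finitely many non-smooth points.
\end{Proposition}

\begin{proof}
First, we find a morphism $\pi:X\to\PP^1$ whose fibers $D$ satisfy $H^2\cdot D=1$. We use that a regular curve of genus $0$ over a separably closed field of odd characteristic is $\PP^1$. We also use that a pencil of divisors $D$ without fixed component is base point free if
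\begin{equation}\label{eq: hodge}
(H^2\cdot D)^2<2H^3.
\end{equation}
Indeed, the Hodge index theorem then gives $0\leq H\cdot D^2<2$, so $H\cdot D^2=0$ by Lemma \ref{lem: RR}(2).

\underline{If $\dim W=1$}, then the Stein factorization of $\wt X\to W$ goes through $\PP^1$, because $H^1(\OO_{\wt X})=0$. For the resulting pencil, $H-nD$ is effective with $n=h^0(X,H)-1\geq g+1$. So $H^2\cdot D=1$ and \eqref{eq: hodge} holds.

\underline{If $\dim W=2$}, then, in the same way, $\wt M|_{\wt S}\sim gE$ for a fiber $E$ of a morphism $\wt S\to\PP^1$. Here we use the equalities $h^1(\OO_{\wt S})=0$ and $h^0(\wt S,\wt M)=g+1$ from the proof of Proposition \ref{prop: elephant}. Since $g\,H\cdot E\leq2g-2$, we have $H\cdot E=1$.

The image of $\wt S$ is a rational normal curve of degree $g$, so $\overline W\subseteq\PP^{g+1}$ is a surface of minimal degree. It is therefore the Veronese surface or a scroll of type $(a,b)$ with $0\leq a\leq b$ and $a+b=g$. The Veronese structure and the rulings are defined over $k$: if $W$ is smooth, its Picard scheme is \'etale, and otherwise its vertex is the common kernel of the quadrics containing it. The Veronese surface would make $H$ divisible by $2$, which contradicts $H\cdot E=1$.

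So a ruling induces a pencil $|D|$ on $X$ such that $H-bD$ is effective, and non-zero if $b=1$. Therefore, $H^2\cdot D$ is at most $1$ if $g=2$, at most $2$ if $g=3$, and at most $3$ in general. In each case \eqref{eq: hodge} holds. The pencil restricts to $|E|$ on $\wt S$, so $H^2\cdot D=H\cdot E=1$.

Next, we put $\pi$ into Weierstrass form. Its geometric fibers are Gorenstein del Pezzo surfaces of degree $1$, hence integral. They have $\chi(\OO)=1$, as the generic fiber is smooth by \cite[Proposition 5.2]{BT}. By \cite{HW} and \cite[Corollary 4.10]{Rei}, such a surface is a sextic $y^2=x^3+a_4(u,v)x+a_6(u,v)$ in $\PP(1,1,2,3)$. So the relative anti-canonical algebra of $\pi$ is locally free and commutes with base change. Completing the square and the cube, we obtain a global equation
$$
X=\{y^2=x^3+a_4x+a_6\},\qquad a_i\in H^0(\PP^1,\Sym^i\cE\otimes\cM^{-i}),
$$
where $\cE=\pi_*\OO_X(H)$ and $\cM$ is a line bundle. All these data lift to $\PP^1_\Lambda$, hence so does $X$.

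Since $\chi(\cE)=\chi(X,H)=g+2$, we can write $\cE=\OO(n)u\oplus\OO(g-n)v$ with $2n\geq g$. The surface $\{u=0\}\in|H-nD|$ is a Weierstrass fibration over $\PP^1$ with dualizing sheaf $\pi^*\OO(-n)$. So its fundamental line bundle $\OO(g-n)\otimes\cM^{-1}$ has degree $2-n$. Thus, the coefficient of $v^i$ in $a_i$ has degree $i(2-n)$, and the coefficient of $uv^5$ in $a_6$ has degree
$$
6(2-n)+(2n-g)=12-4n-g.
$$
If $n\geq3$, these three coefficients vanish, and $X$ is not regular along $\{u=x=y=0\}$. So $n\leq2\leq g$.

It follows that $\cE$ is globally generated, that $\dim W=2$, and that the base locus of $|H|$ is $\{u=v=0\}$. The generic member $S$ is a Weierstrass fibration with this base locus as its zero section. It is smooth along the zero section and regular elsewhere. Its generic fiber is a regular Weierstrass cubic, which is smooth since $p>3$. So $S$ has finitely many non-smooth points.
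\end{proof}

\begin{Theorem}\label{thm: K3}
A general member of $|-K_X|$ is a smooth K3 surface, and the set $\Sigma$ of non-smooth points of $X$ is finite.
\end{Theorem}

\begin{proof}
The generic member $S$ is regular with finitely many non-smooth points. If $\dim W\leq2$, this is Proposition \ref{prop: weierstrass}. If $\dim W=3$, it follows from Proposition \ref{prop: free}, since $S$ contains a smooth ample curve. By Proposition \ref{prop: elephant} and Corollary \ref{cor: K3}, $S$ is a smooth K3 surface. Then $X$ is smooth along an ample divisor, so $\Sigma$ is finite.
\end{proof}

\section{Lifting to characteristic zero}\label{sec: lift}

In this section, we assume in addition that $\dim W=3$ and $\Sigma\neq\emptyset$. Write $\Omega^i=\Omega^i_{X/k}$ and $\Omega^i_\abs=\Omega^i_{X/\FF_p}$. Our goal is the vanishing of $H^1(X,\Omega^1(-H))$.

This vanishing is insensitive to field extensions, so we may assume that $k$ is the separable closure of a finitely generated field. Then $X$ is a limit of smooth $\FF_p$-schemes along \'etale maps. So $\Omega^1_\abs$ is locally free of finite rank and carries a Cartier operator $C$. The exact sequence
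\begin{equation}\label{eq: cotangent}
0\to\Omega^1_{k/\FF_p}\otimes\OO_X\to\Omega^1_\abs\to\Omega^1\to0
\end{equation}
shows that $\Omega^1$ has depth at least $2$ along $\Sigma$. By Lemma \ref{lem: RR}, it also identifies $H^1(X,\Omega^1_\abs)$ with $U:=H^1(X,\Omega^1)$.

A smooth member $S$ of $|H|$ has $H^0(S,\Omega^1_S)=0$ by the theorem of Rudakov and Shafarevich \cite{RS}. The conormal sequence gives $H^0(S,\Omega^1|_S)=0$, and hence $H^0(X,\Omega^1)=0$.

The next lemma is where the non-smooth point is used. For $s\in H^0(X,H)$, the differential $ds$ is well defined modulo $s$.

\begin{Lemma}\label{lem: key}
Let $\{X_j\}$ be an open cover of $X$. Let $\beta_j(s)\in H^0(X_j,\Omega^2)$ depend on $s\in H^0(X,H)$ as homogeneous polynomials of degree $d\in\{0,1\}$. Assume that the forms $\beta_j(s)\wedge ds$ agree modulo $s$ on overlaps, identically in $s$. Then $\beta_j(s)$ restricts to zero on every smooth member $\{s=0\}$, over any extension of $k$.

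In particular, every global section of $\Omega^2$ vanishes on $X\setminus\Sigma$.
\end{Lemma}

\begin{proof}
Let $\mathcal S\subseteq X\times|H|$ be the universal member. Via the canonical map $\Omega^3\to\omega_X=\OO_X(-H)$, the forms $\beta_j(s)\wedge ds$ define a section of the pullback of $\OO_{|H|}(d+1)$ to $\mathcal S$. Since $H^0(X,-H)=H^1(X,-H)=0$, this section comes from a form $q$ of degree $d+1\leq2$ on $H^0(X,H)$, with coefficients in $k$.

Let $P$ be a singular point of $\overline X$. The image of $\Omega^3\to\omega_X$ is $\omega_X$ times the Jacobian ideal, so this map vanishes at $P$. Hence, $q$ vanishes on the hyperplane $\{s\mid s(P)=0\}$. If $q\neq0$, then its linear factors are defined over $k$, because $k$ is separably closed and $p\neq2$. Then $\varphi(P)$ is $k$-rational, contrary to Proposition \ref{prop: free}(2). So $q=0$, which is the first claim.

For a global $\beta$ and a smooth member $S$, it follows that $\beta|_S$ lies in the kernel $\Omega^1_S(-H)$ of $\Omega^2|_S\to\Omega^2_S$. This sheaf has no sections, and the smooth members cover a dense subset of $X$.
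\end{proof}

Let $Z^1\subseteq\Omega^1_\abs$ be the sheaf of closed forms and let $\iota$ be the inclusion. We have $H^2_{\rm fppf}(X,\mu_p)=H^1_{\text{\'et}}(X,\OO^\times/\OO^{\times p})$, and there is an exact sequence of \'etale sheaves
\begin{equation}\label{eq: dlog}
0\to\OO^\times/\OO^{\times p}\xrightarrow{\ \rm dlog\ }Z^1\xrightarrow{\ \iota-C\ }\Omega^1_\abs\to0.
\end{equation}
Over a perfect field, the following lemma is a standard consequence of the absence of $2$-forms; compare \cite{GK}.

\begin{Lemma}\label{lem: log}
The $k$-vector space $U$ is spanned by the image of $H^2_{\rm fppf}(X,\mu_p)$.
\end{Lemma}

\begin{proof}
The kernel of $C$ is $d\OO_X\cong\OO_X/\OO_X^p$, which has no higher cohomology by Lemma \ref{lem: RR}. So $C:H^1(Z^1)\to U$ is bijective, and $\iota C^{-1}$ is a $p$-linear endomorphism of $U$. We claim that its linearization $k\otimes_{k^p}H^1(Z^1)\to U$ is injective, hence bijective. As $k$ is separably closed, $U$ is then spanned by the fixed vectors of $\iota C^{-1}$, and \eqref{eq: dlog} finishes the proof.

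Suppose that $\sum a_i\otimes\alpha_i$ is a non-zero element of the kernel with the least number of terms, and normalize it so that $a_1=1$. In terms of \v Cech cocycles, $\sum a_i\alpha_{i,jl}=\eta_l-\eta_j$ for absolute $1$-forms $\eta_j$. Therefore,
$$
\sum da_i\wedge\alpha_{i,jl}=d\eta_l-d\eta_j.
$$
So the images of the $d\eta_j$ in $\Omega^2$ glue, and they vanish outside $\Sigma$ by Lemma \ref{lem: key}.

Outside $\Sigma$, the sequence \eqref{eq: cotangent} induces a filtration of $\Omega^2_\abs$ with graded pieces $\Omega^2$, $\Omega^1_{k/\FF_p}\otimes\Omega^1$ and $\Omega^2_{k/\FF_p}\otimes\OO_X$. Thus, $d\eta_j$ defines a section $\gamma_j$ of $\Omega^1_{k/\FF_p}\otimes\Omega^1$, which extends over $\Sigma$ by the depth bound. We conclude that $\sum da_i\otimes\iota\alpha_i=0$ in $\Omega^1_{k/\FF_p}\otimes U$.

For every derivation $\partial$ of $k$, the element $\sum\partial(a_i)\otimes\alpha_i$ is therefore a shorter element of the kernel, hence zero. So all $a_i$ lie in $k^p$, and there is only one term. Now the $d\eta_j$ glue to a form $\theta$, and the $\gamma_j$ glue to an element of $\Omega^1_{k/\FF_p}\otimes H^0(X,\Omega^1)=0$. So $\theta\in\Omega^2_{k/\FF_p}$. Restricting to a $k$-point of $X$ shows that $\theta=d\eta$ with $\eta\in\Omega^1_{k/\FF_p}$. Then $\alpha_1$ is the coboundary of the closed forms $\eta_j-\eta$, a contradiction.
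\end{proof}

By Proposition \ref{prop: free} and Theorem \ref{thm: K3}, there is a pencil in $|H|$ over $k$ whose base curve $B$ is smooth and whose member $S$ over $k(t)$ is smooth. We fix such a pencil.

\begin{Lemma}\label{lem: lefschetz}
The restriction map $H^2_{\rm fppf}(X,\mu_p)\to H^2_{\rm fppf}(\overline S,\mu_p)$ is injective.
\end{Lemma}

\begin{proof}
Every geometric member of the pencil is smooth along the connected ample curve $B$, hence integral. So $\Pic(S)$ is the quotient of $\Pic({\rm Bl}_BX)$ by the class of a fiber, and $\Pic(X)\to\Pic(S)$ is bijective. The map $\Br(X)\to\Br(S)$ is injective, because $X$ is regular and has the same function field as $S$. By the Kummer sequence, restriction to $S$ is injective on $H^2(-,\mu_p)$.

The Picard scheme of $S$ is \'etale and torsion free. So, by the Leray spectral sequence, a class on $S$ that dies on $\overline S$ comes from $k(t)$. It can therefore be detected at a point of $B(k)\subseteq S(k(t))$. If it also comes from $X$, then its value at this point comes from $H^2_{\rm fppf}(k,\mu_p)=\Br(k)[p]=0$.
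\end{proof}

\begin{Proposition}\label{prop: unobstructed}
We have $H^1(X,\Omega^1(-H))=0$.
\end{Proposition}

\begin{proof}
Let $\kappa$ be the ground field of $\overline S$, let $s_0$ be its equation, and let $N$ be the kernel of $U\otimes\kappa\to H^1(\overline S,\Omega^1_{\overline S})$. Since $H^0(S,\Omega^1|_S)=0$ and $H^1(S,-H)=0$, multiplication by $s_0$ identifies $H^1(X,\Omega^1(-H))\otimes\kappa$ with $N$. We have to show that $N=0$.

By Lemma \ref{lem: log}, we can choose $\alpha_1,\ldots,\alpha_r\in H^2_{\rm fppf}(X,\mu_p)$ mapping to a basis of $U$. We represent their images in $H^1(Z^1)$ by cocycles $\alpha_{i,jl}$, and we view $N$ as a subspace of $\kappa^r$. For a cocycle $\xi_{jl}$ with values in $\Omega^1(-H)$ and $s\in H^0(X,H)$, write
$$
s\,\xi_{jl}=\sum_ia_i(s)\,\alpha_{i,jl}+\eta_l(s)-\eta_j(s)
$$
in $\Omega^1$, where $a_i$ and $\eta_j$ are linear in $s$. The $\alpha_{i,jl}$ are closed, and $d(s\,\xi_{jl})\wedge ds\equiv0$ modulo $s$. So Lemma \ref{lem: key} applies to $\beta_j(s)=d\eta_j(s)$, and the forms $\eta_j(s_0)$ are closed on $\overline S$. This shows that
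\begin{equation}\label{eq: closed}
\sum_ib_i\,{\rm dlog}(\alpha_i|_{\overline S})=0\quad\text{in }H^1(\overline S,Z^1_{\overline S})\quad\text{for all }(b_i)\in N.
\end{equation}
Applying the Cartier operator of $\overline S$, we find that $(b_i)\in N$ implies $(b_i^{1/p})\in N$. Hence, $N$ is defined over $\FF_p$.

If $N\neq0$, then \eqref{eq: closed} gives a non-trivial $\FF_p$-linear combination $\alpha$ of the $\alpha_i$ with ${\rm dlog}(\alpha|_{\overline S})=0$. The sequence \eqref{eq: dlog} on $\overline S$ and the vanishing of $H^0(\overline S,\Omega^1_{\overline S})$ then give $\alpha|_{\overline S}=0$. This contradicts Lemma \ref{lem: lefschetz}.
\end{proof}

\section{Non-smooth regular Fano threefolds}

We can now prove the theorems of the introduction.

\subsection{In characteristic at least $23$}

\begin{Theorem}\label{thm: structure}
Let $k$ be separably closed with $p\geq 23$, and let $X$ be a regular and geometrically normal Fano threefold over $k$ which is not smooth. Then:
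\begin{enumerate}
\item A general member of $|-K_X|$ is a smooth K3 surface, and $\Sigma$ is finite.
\item $X$ has a flat projective lift to $\Lambda$, whose geometric generic fiber $Y$ is a smooth Fano threefold.
\item $(p-1)\cdot|\Sigma|\leq b_3(Y)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Claim (1) is Theorem \ref{thm: K3}.

If $\dim W\leq2$, the lift exists by Proposition \ref{prop: weierstrass}. Assume that $\dim W=3$. As $X$ is a generically smooth local complete intersection, the obstructions to lifting lie in ${\rm Ext}^2(\Omega^1,\OO_X)$. This space is dual to $H^1(X,\Omega^1(-H))$, so it vanishes by Proposition \ref{prop: unobstructed}. The resulting formal lift is algebraizable, because the inverse of its relative dualizing sheaf is ample.

In either case, the lift is proper over $\Lambda$ with regular special fiber, so it is regular. Its generic fiber is then regular of characteristic $0$, hence smooth, and it is Fano since ampleness is an open condition. This proves (2).

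For (3), consider the exact sequence of Galois modules
$$
H^3(Y,\QQ_\ell)\to\bigoplus_{x\in\Sigma}\Phi_x\to H^4(\overline X,\QQ_\ell).
$$
Wild inertia acts trivially on the last term. On the middle term it acts through a finite group and without invariants, by Proposition \ref{prop: milnor}(1). So the second map is zero, and Proposition \ref{prop: milnor}(3) gives the claim.
\end{proof}

\subsection{In characteristic greater than $61$}

By the classification of Iskovskikh, Mori and Mukai \cite[Chapter 12]{IP}, every smooth Fano threefold in characteristic $0$ has $b_3\leq60$, with one exception. The exception is the sextic double solid, which has $b_3=104$, Picard rank $1$ and $(-K)^3=2$.

\begin{Proposition}\label{prop: sextic}
In the situation of Theorem \ref{thm: structure}, assume that $p>61$. Then $p\leq103$, the threefold $X$ is a double cover of $\PP^3$ branched over a sextic, $|\Sigma|=1$, and $H^0(X,T_{X/k})=0$.
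\end{Proposition}

\begin{proof}
By Theorem \ref{thm: structure}(3), $Y$ is a sextic double solid, $p\leq103$ and $|\Sigma|=1$. The lift of Proposition \ref{prop: weierstrass} is fibered over $\PP^1$, so that case does not occur. Thus, $\dim W=3$ and $g=2$, and $\varphi$ is a double cover of $\PP^3$. Write
$$
X=\{w^2=F(x_0,\ldots,x_3)\}\subseteq\PP(1,1,1,1,3).
$$
The partial derivatives of $F$ have a single common zero $z\in\PP^3_k$. It is not rational by Proposition \ref{prop: free}(2), so it has degree at least $p$. Let $P$ be the geometric point over $z$. A quadric meets two general linear combinations of the partial derivatives in a finite scheme of length $50<p$. So $z$ lies on no quadric.

Suppose that $X$ has a non-zero global vector field. It acts on the anti-canonical ring, and so gives a non-scalar linear vector field $\delta$ with $\delta(F)\in kF$. After subtracting a multiple of the Euler field, we have $\delta(F)=0$. The zero scheme of $\delta$ in $\PP^3_k$ is cut out by quadrics, so $\delta$ does not vanish at $P$.

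Over $\bar k$, the semisimple part $\delta_s$ and the nilpotent part $\delta_n$ of $\delta$ both annihilate $F$. Since $\delta_n^4=0$ on linear forms and $p>18$, the exponential of $\delta_n$ defines a $\mathbb G_a$-action preserving $F$. This action fixes the unique singular point $P$, so $\delta_n$ vanishes at $P$. Hence, $\delta_s$ does not.

Choose coordinates with $\delta_s=\sum\lambda_ix_i\partial_{x_i}$. Then $P$ is not a coordinate point, so the sextic is not singular at any coordinate point. Thus, for every $i$, the polynomial $F$ contains a monomial $x_i^5x_{j(i)}$, which gives $\lambda_{j(i)}=-5\lambda_i$. The numbers $(-5)^m-1$ for $1\leq m\leq4$ are $-6$, $24$, $-126$ and $624$, all prime to $p$. So $\lambda_i=0$ on each cycle of the map $i\mapsto j(i)$, and then for all $i$. This contradicts $\delta_s\neq0$.
\end{proof}

\begin{Theorem}\label{thm: smooth}
A regular and geometrically normal Fano threefold $X$ over an arbitrary field $k$ of characteristic $p$ is smooth if $p>103$. It is also smooth if $p>61$ and either $(-K_X)^3\neq2$ or $H^0(X,T_{X/k})\neq0$. In both of these cases, the bound $61$ is optimal.
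\end{Theorem}

\begin{proof}
The hypotheses and the conclusion are unchanged by passing to the separable closure, so smoothness follows from Proposition \ref{prop: sextic}. The threefold of Example \ref{ex: Klein} is not smooth, has $(-K_X)^3=4$, and has non-zero global vector fields. This shows optimality.
\end{proof}

\end{document}
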